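\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{known}{Theorem}
\renewcommand{\theknown}{\Alph{known}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\Ex}{\mathbf{E}}
\newcommand{\Var}{\mathbf{Var}}
\newcommand{\Cov}{\mathbf{Cov}}
\newcommand{\Ent}{\mathbf{Ent}}
\newcommand{\AI}{\tilde{I}}

\title{\bf Optimal decision tree approximation and the sharp KKL constant over product probability spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\begin{abstract}
Hatami proved that a function $f:[0,1]^n\to\{0,1\}$ of total influence at most $B$ agrees, outside a set of measure $\epsilon$, with a decision tree of depth $e^{O(B/\epsilon^2)}$. We determine the optimal depth up to a polynomial factor. For $B\ge1$ and $\epsilon\le 1/4$ it is
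\[
\Big(\frac B\epsilon\Big)^{O(1)}\exp\Big(\frac{1}{e\ln 2}\cdot\frac{B}{\epsilon}\Big).
\]
We also find the best constant in the exponent for every other base probability space, and for Keller's entropy influence on $[0,1]^n$.

The same argument gives the asymptotically sharp constants in the KKL and BKKKL inequalities, for every value of the mean. In particular, a balanced Boolean function on $\{0,1\}^n$ has a variable of influence at least $(1-o(1))\frac{\ln n}{n}$, which matches the tribes function. The proof uses the OSSS inequality in place of hypercontractivity.
\end{abstract}

\noindent{\sc AMS Subject Classification:} 06E30, 28A35, 60C05.\\
{\sc Keywords:} influence, decision tree, KKL inequality, tribes.

\section{Introduction}

Two basic theorems describe Boolean functions with small influences on the discrete cube. Kahn, Kalai and Linial~\cite{KKL} showed that a balanced function has a variable of influence $\Omega(\ln n/n)$. Friedgut~\cite{F98} showed that a function of total influence $B$ is $\epsilon$-close to a function of $e^{O(B/\epsilon)}$ variables. The first theorem extends to all product spaces~\cite{BKKKL}. Dinur and Friedgut conjectured that the second does too (see~\cite{F04}). Hatami~\cite{H09} refuted this, and proved that one can instead approximate by a decision tree of depth $e^{O(B/\epsilon^2)}$. Keller~\cite{Kel} obtained the same depth from a weaker hypothesis, a bound on the total entropy influence.

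Later structure theorems concern the still smaller variational influence. They give approximation by pseudo-juntas~\cite{H12}, by narrow DNFs~\cite{LM}, and, in work communicated by Filmus and Minzer~\cite{FM}, by decision lists of width $2^{O(B/\epsilon)}$. Such functions need not be close to shallow decision trees, as the union of $n$ independent events of probability $1/n$ shows.

We determine the depth needed in Hatami's theorem. For a probability space $(X,\mu)$ put
\[
c_X=\sup_{S\subseteq X}\ \mu(S)\ln\frac1{\mu(S)} .
\]
This equals $1/e$ for $[0,1]$, and $p\ln(1/p)$ for a $p$-biased bit with $p\le1/2$. Our main result, Theorem~\ref{thm:main}, says that on $X^n$ depth
\[
C\Big(1+\frac B\epsilon\Big)^5\exp\Big(\frac{c_X}{\ln2}\cdot\frac B\epsilon\Big)
\]
suffices. Lemma~\ref{lem:lower} shows that for no $X$ can the constant $c_X/\ln2$ be lowered. Keller's theorem is sharpened in the same way.

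Finding this constant is tied to finding the best constant in the KKL inequality. For balanced functions on the cube, the best earlier lower bound on the largest influence that we know of is $(\frac12-o(1))\frac{\ln n}n$ (see~\cite{FS,Ros}). The tribes function of Ben-Or and Linial~\cite{BL} has influences $(1+o(1))\frac{\ln n}n$. Corollary~\ref{cor:kkl} closes this gap: tribes are asymptotically optimal for every base space and every mean. It also confirms the constant predicted by Falik and Samorodnitsky~\cite{FS} for the sum of the squares of the influences.

From~\cite{H09} we take the idea of querying the most influential variable and charging the query to the total influence. Our one external tool is the inequality of O'Donnell, Saks, Schramm and Servedio~\cite{OSSS}, which was applied to such greedy trees in~\cite{BLT}. We compare trees by putting a price on each query, much as in cost-complexity pruning~\cite{BFOS}. The new ingredient is a potential obtained by integrating over all prices. We show that one greedy query lowers it by at most about $c_X$ times the influence of the queried variable.

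\section{Definitions and known facts}

\subsection{Notation}

The letter $C$ stands for positive universal constants, and a subscript on $O(\cdot)$ lists the parameters on which the implied constant depends. All sets, functions and trees are measurable. The space $X^n$ carries the measure $\mu^n$, and we assume $c_X>0$. We write $t_+=\max(t,0)$ and use the convention $0\ln 0=0$. For a random variable $Y\ge0$ let $\Ent[Y]=\Ex[Y\ln Y]-\Ex[Y]\ln\Ex[Y]$. This functional is convex and positively homogeneous, hence subadditive.

Put $\beta=2\ln2$, and for $t\in[0,1]$ define
\[
h(t)=t\ln\frac1t+(1-t)\ln\frac1{1-t},\qquad
\phi(t)=s\ln\frac1s\quad\text{where } s=\max(t,1-t).
\]
The function $\ln(1/s)/(1-s)$ decreases on $(0,1)$, equals $\beta$ at $s=1/2$, and tends to $1$ as $s\to1$. Therefore
\begin{equation}\label{eq:elem}
t(1-t)\le\phi(t)\le\beta t(1-t),\qquad
\beta(1-p)\le\ln\frac1p\quad(0<p\le\tfrac12).
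\end{equation}
Since $\phi$ is concave, we also have $\phi(t)\ge\ln2\cdot\min(t,1-t)$.

\subsection{Influences}

For $f:X^n\to\{0,1\}$, the $i$-th \emph{fiber} through $x$ consists of the points that agree with $x$ outside coordinate $i$. Let $m_i(x)$ be the mean of $f$ on this fiber.

\begin{definition}
The \emph{influence} $I_f(i)$ is the probability that $f$ is non-constant on the $i$-th fiber through a random point. The \emph{variational influence} and the \emph{entropy influence} are
\[
\AI_f(i)=\Ex[m_i(1-m_i)],\qquad H_f(i)=\Ex[h(m_i)].
\]
The sums over $i$ are denoted by $I_f$, $\AI_f$ and $H_f$.
\end{definition}

We have $4\AI_f(i)\le I_f(i)$ and $2\AI_f(i)\le H_f(i)\le\ln2\cdot I_f(i)$. The entropy influence was introduced in~\cite{Kel}, with logarithms to base~$2$.

\subsection{Decision trees}

A \emph{decision tree} $T$ queries coordinates of $x\in X^n$ one at a time, never repeating a coordinate. Its next query, and its decision to stop, depend on the answers so far. The tree with no queries is allowed. Once its leaves are labeled, it computes a function. Its \emph{depth} is the largest number of queries it makes.

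Let $\pi_j(T)$ be the probability that $T$ queries coordinate $j$, and let $R(T)=\sum_j\pi_j(T)$ be the expected number of queries. We write $\Ex[f|T]$ for the conditional expectation of $f$ given the leaf reached.

The result to be improved is the following.

\begin{known}[Hatami~\cite{H09}, Keller~\cite{Kel}]\label{thm:hatami}
If $f:[0,1]^n\to\{0,1\}$ has $I_f\le B$, or only $H_f\le B$, then for each $\epsilon>0$ some Boolean $g$ with a decision tree of depth at most $e^{CB/\epsilon^2}$ satisfies $\|f-g\|_2^2\le\epsilon$.
\end{known}

We will use the two-function form of the OSSS inequality.

\begin{known}[\cite{OSSS}]\label{thm:osss}
If $f,g:X^n\to\{0,1\}$ and $T$ computes $g$, then
\[
|\Cov[f,g]|\le\sum_j\pi_j(T)\,\AI_f(j).
\]
\end{known}

It is stated in~\cite{OSSS} for finite $X$, so we recall why it holds in general. Take independent $x,y\in X^n$. Obtain $u^t$ from $x$ by copying from $y$ the first $t$ coordinates that $T$ queries on $x$ (all of them, if there are fewer). Then $u^n$ has law $\mu^n$ and is independent of $g(x)$, so
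\[
\Cov[f,g]=\Ex\big[(g(x)-\tfrac12)(f(u^0)-f(u^n))\big].
\]
Condition on the first $t-1$ answers, and suppose the next query is $j$. Then $u^{t-1}$ has law $\mu^n$, and $u^t$ is obtained from it by resampling coordinate $j$. Thus $|f(u^{t-1})-f(u^t)|$ has conditional mean $2\AI_f(j)$. Summing over $t$ gives the inequality.

\section{Main Results}

\subsection{A lower bound on the depth}

We begin with the functions that dictate the constants. They are the tribes of~\cite{BL} over biased bits; variants of tribes were used for a similar purpose in~\cite{Kel}.

\begin{example}\label{ex:tribes}
Fix $S\subseteq X$ with $p=\mu(S)\in(0,1)$, and call $1_S(x_j)$ the $j$-th \emph{bit} of $x$. Split $n=Mw$ coordinates into $M$ blocks of size $w$. Let $F(x)=1$ if all the bits in some block equal $1$, and $F(x)=0$ otherwise. With $q=p^w$ we have
\[
\Pr[F=0]=(1-q)^M,\qquad I_F(i)=p^{w-1}(1-q)^{M-1},\qquad \AI_F(i)\le q .
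\]
\end{example}

\begin{lemma}\label{lem:lower}
Let $S$ and $p$ be as above, let $B\ge1$ and $0<\epsilon\le1/4$, and put $L=B/\epsilon$. There is a Boolean function $f$ of finitely many bits with $I_f\le B$ and the following property. If a Boolean $g$ has a decision tree of depth $d$ and $\|f-g\|_2^2\le\epsilon$, then
\[
\ln(1+d)\ge\frac{p\ln(1/p)}{\ln2}\,L-O_p(\ln L).
\]
\end{lemma}

\begin{proof}
Since $L\ge4$, we may assume that $L$ is large in terms of $p$. In Example~\ref{ex:tribes} take the least $M$ with $(1-q)^M\le1/2$. Then $|\Ex F-\frac12|\le q$ and $(M-1)q\le\ln2$, so
\[
I_F\le\frac wp\cdot\frac{\ln2+q}{2(1-q)}=\frac{w\ln2}{2p}+O_p(1).
\]

On separate coordinates we build an event $E$ whose probability $\sigma$ lies between $2\epsilon(1+1/L)$ and $2\epsilon(1+2/L)$. Choose $j\ge0$ with $p^{j+1}<2\epsilon(1+2/L)\le p^j$. Let $E$ require that $j$ given bits equal $1$, and that $k$ further bits form a string lexicographically at most a fixed string. Each string has probability at most $\max(p,1-p)^k$, so for large $k$ the fixed string can be chosen to put $\sigma$ in the required interval. The $t$-th of the $k$ bits matters only if the preceding ones agree with the fixed string. Hence
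\[
I_{1_E}\le jp^{j-1}+O_p(p^j)=O_p(\epsilon\ln(1/\epsilon))=O_p(\epsilon\ln L).
\]

Let $f(y,x)=1_E(y)F(x)$. For $w\le pL/\ln2$ we get
\[
I_f\le\sigma I_F+I_{1_E}\le\epsilon\Big(\frac{w\ln2}{p}+O_p(\ln L)\Big).
\]
So $I_f\le B$ for some $w=pL/\ln2-O_p(\ln L)$.

For each $y\in E$ the function $G=g(y,\cdot)$ has a tree of depth at most $d$. By Theorem~\ref{thm:osss},
\[
\Pr[F\ne G]=\Ex F\,(1-\Ex G)+(1-\Ex F)\,\Ex G-2\Cov[F,G]\ge\tfrac12-q-2dq .
\]
Thus $\sigma(\frac12-q(1+2d))\le\epsilon$, which forces $2q(1+2d)\ge1/(L+1)$. Taking logarithms finishes the proof.
\end{proof}

\subsection{The optimal depth}

\begin{theorem}\label{thm:main}
Let $f:X^n\to\{0,1\}$ and $B,\epsilon>0$. Suppose that $I_f\le B$ and put $c=c_X$, or suppose that $H_f\le B$ and put $c=1$. Then there is $g:X^n\to\{0,1\}$ with $\|f-g\|_2^2\le\epsilon$ that has a decision tree of depth at most
\[
C\Big(1+\frac B\epsilon\Big)^5\exp\Big(\frac{c}{\ln2}\cdot\frac B\epsilon\Big).
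\]
\end{theorem}

By Lemma~\ref{lem:lower}, the constant $c_X$ is best possible for every $X$. For $B\ge1$ and $\epsilon\le1/4$, the logarithm of the optimal depth under the hypothesis $I_f\le B$ is therefore
\[
\frac{B}{(e\ln2)\,\epsilon}+O\Big(\ln\frac B\epsilon\Big)\ \text{ on }[0,1]^n,
\qquad
\frac{B}{2\epsilon}+O\Big(\ln\frac B\epsilon\Big)\ \text{ on }\{0,1\}^n .
\]
The functions of Lemma~\ref{lem:lower} satisfy $H_f=h(p)I_f$, and $p\ln(1/p)/h(p)\to1$ as $p\to0$. So the constant $c=1$ for the entropy influence is also best possible on $[0,1]^n$.

The proof occupies Sections~\ref{sec:potential}--\ref{sec:proof}. We first reduce to finite spaces, as in~\cite{H09}.

\begin{remark}\label{rem:finite}
The function $f$ is measurable for $\mathcal G^{\otimes n}$, where $\mathcal G$ is generated by an increasing sequence of finite algebras $\mathcal G_r$ on $X$. Let $f^{(r)}$ be the indicator of $\Ex[f|\mathcal G_r^{\otimes n}]>1/2$. View it as a function on $X_r^n$, where $X_r$ is the finite space of non-null atoms of $\mathcal G_r$. Clearly $c_{X_r}\le c_X$. By martingale convergence $f^{(r)}\to f$ in $L^1$. Hence the mean, the variational influences and the entropy influences converge.

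For $b\in\{0,1\}$ let $A_b=\{m_i=b\}$. This event does not depend on coordinate $i$, and $f=b$ almost everywhere on it. Wherever $\Pr[A_b|\mathcal G_r^{\otimes n}]>1/2$, the function $f^{(r)}$ thus equals $b$ on the whole $i$-th fiber. The probability of this condition tends to $\Pr[A_b]$, and $\Pr[A_0]+\Pr[A_1]\ge1-I_f(i)$. Hence $\limsup_r I_{f^{(r)}}(i)\le I_f(i)$.

For large $r$ we can therefore apply the finite case of Theorem~\ref{thm:main} to $f^{(r)}$, with parameters $B'>B$ and $\epsilon'<\epsilon$ such that $B'/\epsilon'\le B/\epsilon+1$. This changes only $C$.
\end{remark}

Until the end of Section~\ref{sec:proof}, $X$ is finite and each of its points has positive measure.

\subsection{A potential function}\label{sec:potential}

Fix $0<\delta\le1/4$ and put $K=\delta^{-2}$. We first round off the corner of $\phi$ at $1/2$. Define $\ell:[0,1]\to\mathbb R$ by $\ell(0)=0$, $\ell(1-t)=\ell(t)$, and
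\[
\ell'(t)=\min\Big(1+\ln(1-t),\ \frac{1/2-t}{\delta}\Big)\qquad(0\le t\le\tfrac12).
\]
Then $\ell$ is concave, $|\ell'|\le1$, and $\ell'$ is $(1/\delta)$-Lipschitz. On $[0,\frac12)$ we have $\phi'(t)=1+\ln(1-t)$. So $\ell\le\phi$, with equality on $[0,\frac12-\delta]$. For $t\le\frac12$ it follows that $\ell(t)\ge\phi((1-2\delta)t)\ge(1-2\delta)\phi(t)$. Thus
\begin{equation}\label{eq:ell}
(1-2\delta)\phi\le\ell\le\phi .
\end{equation}

For $a\in[0,1]$ let
\[
D_a(t)=\ell(a)+\ell'(a)(t-a)-\ell(t).
\]
This function is convex and non-negative, and it vanishes at $a$. Let $\psi_a$ be the function that agrees with $D_a$ at $0$, $a$ and $1$, and is linear on $[0,a]$ and on $[a,1]$. By convexity $D_a\le\psi_a$.

\begin{lemma}\label{lem:psi}
\begin{enumerate}
\item[(a)] The function $\psi_a$ is $1$-Lipschitz. For $0<a<1$, the absolute values of its two slopes sum to at most $\beta$.
\item[(b)] We have $D_a(t)\le(t-a)^2/(2\delta)$. For $u>0$, the function $\min(u,D_a)$ is $\sqrt{2u/\delta}$-Lipschitz.
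\end{enumerate}
\end{lemma}

\begin{proof}
(a) The right and left slopes have absolute values
\[
\frac{\ell(a)}{1-a}+\ell'(a)\qquad\text{and}\qquad\frac{\ell(a)}a-\ell'(a).
\]
Their sum is $\ell(a)/(a(1-a))$, which is at most $\beta$ by \eqref{eq:elem}. For $a\le\frac12$ the first is at most $-\ln(1-a)+1+\ln(1-a)=1$. For $a\ge\frac12$ it is at most $1$ because $\ell(a)\le1-a$ and $\ell'(a)\le0$. The second is at most $1$ by symmetry.

(b) We have $D_a(a)=D_a'(a)=0$, and $0\le D_a''\le1/\delta$ almost everywhere. This gives the first claim. It also gives $D_a'(t)^2=\int_a^t2D_a'D_a''\le2D_a(t)/\delta$, which implies the second.
\end{proof}

Let $f:X^n\to\{0,1\}$ have mean $\rho$, and let $\lambda\ge0$ be the price of a query. Taking maxima over the finitely many unlabeled decision trees, define
\begin{align*}
U_\lambda(f)&=\max_T\Big(\ell(\rho)-\Ex\,\ell(\Ex[f|T])-\lambda R(T)\Big),\\
Z_{\lambda,a}(f)&=\max_T\Big(\Ex\,\psi_a(\Ex[f|T])-\lambda R(T)\Big),
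\qquad Z_\lambda(f)=\min_{a\in[0,1]}Z_{\lambda,a}(f),\\
W_\lambda(f)&=\min\Big(U_\lambda(f),\ (Z_\lambda(f)-K\lambda)_+\Big).
\end{align*}
The tree with no queries shows that all of these are non-negative. They are continuous and non-increasing in $\lambda$. The minimum over $a$ is attained, since $Z_{\lambda,a}(f)$ is jointly continuous in $(\lambda,a)$. Our potential is
\[
\Psi(f)=\int_0^{\delta^5}\big(\ell(\rho)-W_\lambda(f)\big)\frac{d\lambda}\lambda .
\]

Here $U_\lambda$ is the best net profit that a tree can make by reducing the loss $\ell$, and $Z_\lambda$ is an upper bound on it that is $1$-Lipschitz in $f$. A query raises the expected profit in two ways: it saves one payment, and it makes the profit random. The fixed fee $K\lambda$ will ensure that only one of these two effects is significant at each step.

\begin{lemma}\label{lem:basic}
For all Boolean $f,f'$ on $X^n$, all $\lambda\ge0$ and all $a\in[0,1]$:
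\begin{enumerate}
\item[(a)] $U_\lambda(f)+D_a(\rho)\le Z_{\lambda,a}(f)$. Consequently $U_\lambda(f)-K\lambda\le W_\lambda(f)\le U_\lambda(f)$.
\item[(b)] $|Z_{\lambda,a}(f)-Z_{\lambda,a}(f')|\le\|f-f'\|_1$, and the same holds for $Z_\lambda$.
\item[(c)] $Z_\lambda(f)\le\sum_j(\beta\AI_f(j)-\lambda)_+$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $T$ and put $G=\Ex[f|T]$. Since $\Ex G=\rho$,
\[
\ell(\rho)-\Ex\,\ell(G)+D_a(\rho)=\Ex D_a(G)\le\Ex\,\psi_a(G).
\]
This proves the first claim of (a). In particular $U_\lambda\le Z_\lambda$, which gives the second.

Part (b) holds because $\psi_a$ is $1$-Lipschitz and conditional expectation is a contraction of $L^1$.

For (c) take $a=\rho$. We may assume $0<\rho<1$, since otherwise $Z_{\lambda,\rho}(f)=0$. We have
\[
\Ex(\rho-G)_+=\Ex(G-\rho)_+=\Cov[f,1_{G>\rho}],
\]
and $T$ computes $1_{G>\rho}$. By Lemma~\ref{lem:psi}(a) and Theorem~\ref{thm:osss},
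\[
\Ex\,\psi_\rho(G)-\lambda R(T)\le\sum_j\pi_j(T)\big(\beta\AI_f(j)-\lambda\big).
\]
Since $0\le\pi_j(T)\le1$, this proves (c).
\end{proof}

The tree that queries every coordinate shows $U_\lambda(f)\ge\ell(\rho)-n\lambda$. Hence
\[
0\le\ell(\rho)-W_\lambda(f)\le(n+K)\lambda,
\]
and $\Psi(f)$ is finite. If $f$ is constant, then $\ell(\rho)=0$ and $\Psi(f)=0$.

\subsection{Querying the most influential variable}

Let $n\ge1$, let $i$ maximize $\AI_f(i)$, and write $v=\AI_f(i)$. For $z\in X$ let $f_z:X^{n-1}\to\{0,1\}$ be the restriction of $f$ to $x_i=z$, and let $\rho_z$ be its mean. In this subsection $\Ex$ without a subscript is the average over $z$. Put
\[
\gamma=\ell(\rho)-\Ex\,\ell(\rho_z),\qquad
\Delta_\lambda=\Ex\,W_\lambda(f_z)+\gamma-W_\lambda(f).
\]
Then
\begin{equation}\label{eq:drop}
\Psi(f)-\Ex\,\Psi(f_z)=\int_0^{\delta^5}\Delta_\lambda\frac{d\lambda}\lambda .
\end{equation}

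Call $Y:X\to[0,\infty)$ \emph{Lipschitz} if $|Y(z)-Y(z')|\le\|f_z-f_{z'}\|_1$ for all $z,z'$. The function $\rho_z$ is Lipschitz, and by Lemma~\ref{lem:basic}(b) so are $Z_{\lambda,a}(f_z)$ and $Z_\lambda(f_z)$. The distance $\|f_z-f_{z'}\|_1$ is at most $I_f(i)$, and its mean over independent $z,z'$ is $2v$. So every Lipschitz $Y$ satisfies
\begin{equation}\label{eq:lip}
\max Y-\min Y\le I_f(i),\qquad
\Ex(Y-\Ex Y)_+=\Ex(\Ex Y-Y)_+\le v .
\end{equation}

One possible tree for $f$ queries $x_i$ and then runs an optimal tree for $f_z$. Therefore
\begin{equation}\label{eq:graft}
\Ex\,U_\lambda(f_z)+\gamma\le U_\lambda(f)+\lambda,\qquad
\Ex\,Z_{\lambda,a}(f_z)\le Z_{\lambda,a}(f)+\lambda .
\end{equation}
The choice of $i$ is used only through the implication
\begin{equation}\label{eq:greedy}
\min_a\Ex\,Z_{\lambda,a}(f_z)\ge K\lambda\quad\Longrightarrow\quad\lambda\le\beta v .
\end{equation}
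Indeed, for $\lambda>0$ the hypothesis and \eqref{eq:graft} give $Z_\lambda(f)\ge(K-1)\lambda>0$, and Lemma~\ref{lem:basic}(c) applies.

Let $a_\lambda$ be a point with $Z_\lambda(f)=Z_{\lambda,a_\lambda}(f)$. Put $\eta_\lambda=2v\sqrt{2K\lambda/\delta}$, so that
\begin{equation}\label{eq:eta}
\int_0^{\delta^5}\eta_\lambda\frac{d\lambda}\lambda=4\sqrt2\,\delta v\le6\delta v .
\end{equation}

\begin{lemma}\label{lem:step}
For all $\lambda>0$ and $a\in[0,1]$,
\begin{align}
\Delta_\lambda&\le\Ex\big(Z_{\lambda,a}(f_z)-K\lambda\big)_++\eta_\lambda,\label{eq:s1}\\
\Delta_\lambda&\le\lambda+\Ex\big(K\lambda-Z_{\lambda,a_\lambda}(f_z)\big)_++\eta_\lambda,\label{eq:s2}\\
\Delta_\lambda&\le\Ex\big(Z_\lambda(f_z)-K\lambda\big)_++\min(\gamma,2K\lambda).\label{eq:s3}
\end{align}
\end{lemma}

\begin{proof}
Put $u=K\lambda$ and $Y(z)=Z_{\lambda,a}(f_z)$. By definition $W_\lambda(f_z)\le(Y-u)_+$. By Lemma~\ref{lem:basic}(a), $W_\lambda(f_z)+D_a(\rho_z)\le Y\le(Y-u)_++u$. Together these give
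\[
W_\lambda(f_z)+D_a(\rho_z)\le(Y-u)_++\min(u,D_a(\rho_z)).
\]
We average over $z$. On the left, $\Ex D_a(\rho_z)=D_a(\rho)+\gamma$. On the right, Lemma~\ref{lem:psi}(b) and the bound $\Ex|\rho_z-\rho|\le2v$ give $\Ex\min(u,D_a(\rho_z))\le D_a(\rho)+\eta_\lambda$. Hence
\begin{equation}\label{eq:star}
\Ex\,W_\lambda(f_z)+\gamma\le\Ex(Y-u)_++\eta_\lambda .
\end{equation}
Since $W_\lambda(f)\ge0$, this proves \eqref{eq:s1}.

For \eqref{eq:s2} take $a=a_\lambda$. If $W_\lambda(f)=U_\lambda(f)$, then $\Delta_\lambda\le\lambda$ by \eqref{eq:graft}. Otherwise
\[
W_\lambda(f)\ge Z_\lambda(f)-u\ge\Ex(Y-u)-\lambda,
\]
again by \eqref{eq:graft}. Subtracting this from \eqref{eq:star} gives \eqref{eq:s2}.

Finally, the definition of $W_\lambda$ gives $\Delta_\lambda\le\Ex(Z_\lambda(f_z)-u)_++\gamma$. Lemma~\ref{lem:basic}(a) and \eqref{eq:graft} give $\Delta_\lambda\le(K+1)\lambda$. These two bounds imply \eqref{eq:s3}.
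\end{proof}

We now integrate these estimates, using the identity
\begin{equation}\label{eq:ident}
\int_0^m(u-y)_+\frac{du}u+\int_m^\infty(y-u)_+\frac{du}u=y\ln\frac ym-y+m
\qquad(m>0,\ y\ge0).
\end{equation}
Every term on the right of \eqref{eq:s1}--\eqref{eq:s3} is non-negative, so we may enlarge its range of integration when convenient.

\begin{lemma}\label{lem:I}
$\Psi(f)-\Ex\,\Psi(f_z)\le(c_X+3\delta)\,I_f(i)$.
\end{lemma}

\begin{proof}
Write $I=I_f(i)$. By continuity there is $\lambda_*\ge0$ with $\Ex Z_{\lambda_*}(f_z)=K\lambda_*$. Let $Y(z)=Z_{\lambda_*}(f_z)$ and $m=\Ex Y=K\lambda_*$.

For $\lambda\le\lambda_*$ we have $Z_{\lambda,a_\lambda}(f_z)\ge Y(z)$, so \eqref{eq:s2} gives
\[
\Delta_\lambda\le\lambda+\Ex(K\lambda-Y)_++\eta_\lambda .
\]
For $\lambda>\lambda_*$ we have $Z_\lambda(f_z)\le Y(z)$. By Lemma~\ref{lem:psi}(b) and \eqref{eq:lip},
\[
\gamma=\Ex D_\rho(\rho_z)\le\frac{\Var[\rho_z]}{2\delta}\le\frac{I^2}{8\delta}.
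\]
Bounding the minimum in \eqref{eq:s3} by the geometric mean, we get
\[
\Delta_\lambda\le\Ex(Y-K\lambda)_++\tfrac12I\sqrt{K\lambda/\delta}.
\]
The last term contributes at most $\delta I$ to \eqref{eq:drop}. Now \eqref{eq:eta}, \eqref{eq:ident} and $v\le I/4$ yield
\begin{equation}\label{eq:two}
\Psi(f)-\Ex\,\Psi(f_z)\le\lambda_*+\Ent[Y]+\tfrac52\delta I .
\end{equation}
If $m=0$, then $Y=0$, only the last term is present, and we are done. Assume $m>0$.

Each of $\lambda_*$ and $\Ent[Y]$ is at most $c_XI$. For the first, consider a non-constant fiber on which the rarer value has probability $p$. Its variance satisfies $\beta p(1-p)\le p\ln(1/p)\le c_X$ by \eqref{eq:elem}. With \eqref{eq:greedy} this gives $\lambda_*\le\beta v\le c_XI$. For the second, subadditivity and \eqref{eq:lip} give
\[
\Ent[Y]\le\int_{\min Y}^{\max Y}\Ent[1_{Y>s}]\,ds\le c_XI .
\]
(For a uniform bit this is the estimate in the usual inductive proof of the edge-isoperimetric inequality.)

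On the other hand, $\ln t\le t-1$ gives $\Ent[Y]\le\Var[Y]/m\le I^2/(4K\lambda_*)$. So the product $\lambda_*\Ent[Y]$ is at most $(\delta I/2)^2$, and one of its factors is at most $\delta I/2$. Hence $\lambda_*+\Ent[Y]\le(c_X+\delta/2)I$, and \eqref{eq:two} proves the lemma.
\end{proof}

The next lemma is needed only for the statements about $H_f$.

\begin{lemma}\label{lem:H}
$\Psi(f)-\Ex\,\Psi(f_z)\le(1+6\delta)\,H_f(i)$.
\end{lemma}

\begin{proof}
This time choose $\lambda_*\ge0$ with $\min_a\Ex Z_{\lambda_*,a}(f_z)=K\lambda_*$, and let $a_*$ attain the minimum. Put $Y(z)=Z_{\lambda_*,a_*}(f_z)$ and $m=\Ex Y=K\lambda_*$. By \eqref{eq:greedy}, $\lambda_*\le\beta v$. If $m=0$, then \eqref{eq:s1} with $a=a_*$ gives $\Delta_\lambda\le\eta_\lambda$ for all $\lambda$, and the lemma follows from \eqref{eq:eta}. Assume $m>0$.

\emph{Small prices.} For $\lambda\le\lambda_*$, the function $Y_\lambda(z)=Z_{\lambda,a_\lambda}(f_z)$ is Lipschitz and has mean at least $m$. Since $Y_\lambda\ge0$, \eqref{eq:lip} gives
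\[
\Ex(K\lambda-Y_\lambda)_+\le\frac{\lambda}{\lambda_*}\Ex(m-Y_\lambda)_+\le\frac\lambda{\lambda_*}\,v .
\]
By \eqref{eq:s2}, this range contributes at most $\lambda_*+v$ to \eqref{eq:drop}, apart from the term $\eta_\lambda$.

\emph{Large prices.} For $\lambda>\lambda_*$, \eqref{eq:s1} with $a=a_*$ gives $\Delta_\lambda\le\Ex(Y-K\lambda)_++\eta_\lambda$. For $y\ge m$, concavity of the logarithm gives
\[
\int_m^\infty(y-u)_+\frac{du}u=\int_m^y\ln\frac sm\,ds\le(y-m)\ln\frac{y+m}{2m}.
\]
So, apart from $\eta_\lambda$, this range contributes at most $\Ex[(Y-m)\zeta]$, where
\[
\zeta=\ln\Big(1+\frac{(Y-m)_+}{2m}\Big)\ge0 .
\]
Put $\xi=\Ex[e^\zeta-1]$. By $Y\ge0$ and \eqref{eq:lip}, we have $\xi\le\min(\frac12,\frac v{2m})$.

For $\omega\in X^{n-1}$, let $S_\omega\subseteq X$ be the set on which $z\mapsto f_z(\omega)$ takes its rarer value, breaking ties arbitrarily. Write $p=\mu(S_\omega)\le\frac12$, so that $v=\Ex_\omega[p(1-p)]$. Since $Y$ is Lipschitz,
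\[
Y(z)-m\le\Ex_{z'}\|f_z-f_{z'}\|_1=\Ex_\omega\big[p+(1-2p)1_{S_\omega}(z)\big].
\]
Fibers with $p=0$ contribute nothing. For the others, Jensen's inequality gives
\[
\Ex\,\zeta\le\ln(1+\xi),\qquad \Ex[1_{S_\omega}\zeta]\le p\ln(1+\xi/p).
\]
Also $(1-2p)\ln(1+\xi/p)\le\ln(1+(1-2p)\xi/p)$ by concavity. Therefore
\[
\Ex[(Y-m)\zeta]\le\Ex_\omega\Big[p\ln\frac1p+p\ln r\Big],
\qquad r=(1+\xi)\big(p+(1-2p)\xi\big).
\]

\emph{The sum.} Since $h(p)\ge p\ln(1/p)+p(1-p)$, the two ranges and \eqref{eq:eta} give
\[
\Psi(f)-\Ex\,\Psi(f_z)\le H_f(i)+\lambda_*+\Ex_\omega[p\ln r]+6\delta v .
\]
We claim that $\lambda_*+\Ex_\omega[p\ln r]\le5\delta v$. As $2v\le H_f(i)$, this will finish the proof.

The bound $\xi\le\frac12$ gives $r\le\frac34$, which settles the case $\lambda_*\le\delta v$. If $\lambda_*>\delta v$, then $\xi\le v/(2K\lambda_*)\le\delta/2$. By \eqref{eq:elem} we have $p\le e^{-\beta(1-p)}$, and also $e^{-\beta(1-p)}\ge\frac14$. Hence
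\[
r\le(1+\xi)(1+4\xi)e^{-\beta(1-p)}\le e^{5\xi-\beta(1-p)}.
\]
Using $\Ex_\omega[p]\le2v$, we obtain $\Ex_\omega[p\ln r]\le10\xi v-\beta v\le5\delta v-\lambda_*$, as claimed.
\end{proof}

\begin{proposition}\label{prop:key}
Every $f:X^n\to\{0,1\}$ satisfies
\[
\Psi(f)\le(c_X+6\delta)\,I_f\qquad\text{and}\qquad\Psi(f)\le(1+6\delta)\,H_f .
\]
\end{proposition}

\begin{proof}
We use induction on $n$. For $n=0$ all the quantities vanish. For the inductive step, combine Lemmas~\ref{lem:I} and~\ref{lem:H} with the identities $I_f=I_f(i)+\Ex\,I_{f_z}$ and $H_f=H_f(i)+\Ex\,H_{f_z}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

Put $L=B/\epsilon$, $\delta=1/(4+L)$ and $\kappa=(1-2\delta)\ln2$. The quantity
\[
V_\lambda=\ell(\rho)-U_\lambda(f)=\min_T\Big(\Ex\,\ell(\Ex[f|T])+\lambda R(T)\Big)
\]
is non-negative, non-decreasing in $\lambda$, and at most $\ell(\rho)-W_\lambda(f)$. So for $0<\lambda<\delta^5$, Proposition~\ref{prop:key} gives
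\[
V_\lambda\ln\frac{\delta^5}\lambda\le\Psi(f)\le(c+6\delta)B .
\]
Take $\lambda=\delta^5\exp(-(c+6\delta)L/\kappa)$. Then $V_\lambda\le\kappa\epsilon$.

Let $T$ attain $V_\lambda$ and put $G=\Ex[f|T]$. By \eqref{eq:ell} we have $\ell(t)\ge\kappa\min(t,1-t)$. Since $\kappa<1$, it follows that
\[
\Ex\min(G,1-G)+\lambda R(T)\le\epsilon .
\]
Label each leaf with the more likely value of $f$ there. The resulting error is $\Ex\min(G,1-G)$. Now cut the tree at depth $\lfloor1/\lambda\rfloor$ and label the new leaves arbitrarily. By Markov's inequality this affects a set of measure at most $\lambda R(T)$. The function $g$ computed by the cut tree thus satisfies $\|f-g\|_2^2\le\epsilon$.

Finally, $c\le1$, $\delta\le1/4$ and $\delta L\le1$ imply $(c+6\delta)L/\kappa\le cL/\ln2+C$. So the depth is at most
\[
1/\lambda\le C(1+L)^5e^{cL/\ln2}.
\]
By Remark~\ref{rem:finite}, the theorem follows for every $X$. \qed

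\subsection{The sharp constant in the KKL and BKKKL inequalities}

Let $X$ again be arbitrary. On the uniform cube, Falik and Samorodnitsky~\cite{FS} proved
\[
\sum_iI_f(i)^2\ge4\Var[f]\exp\Big(-\frac12\cdot\frac{I_f}{\Var[f]}\Big).
\]
They conjectured that $\frac12$ can be replaced by $\frac{\ln2}2$, which is $c_{\{0,1\}}$. The next theorem has the conjectured constant, and it has $\phi(\rho)\ge\Var[f]$ in place of the variance. It loses a polynomial factor in front, so it does not give their conjecture in its exact form.

\begin{theorem}\label{thm:kkl}
Let $f:X^n\to\{0,1\}$ have mean $\rho\in(0,1)$. Put $L=I_f/\phi(\rho)$ and $c=c_X$, or put $L=H_f/\phi(\rho)$ and $c=1$. Then
\[
\sum_{i=1}^n\AI_f(i)^2\ge\frac{\phi(\rho)}{C(1+L)^5}\,e^{-cL}.
\]
\end{theorem}

\begin{proof}
The right side decreases in $c$ and $L$, so by Remark~\ref{rem:finite} we may take $X$ finite. Let $Q=\sum_i\AI_f(i)^2>0$, $\delta=1/(4+L)$ and $\lambda_1=Q/\phi(\rho)$. If $\lambda_1\ge\delta^5$ we are done, so assume otherwise.

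Lemma~\ref{lem:basic}(c), the inequality $(t-\lambda)_+\le t^2/(4\lambda)$ and $\beta<2$ give $W_\lambda(f)\le Q/\lambda$. Restrict the integral defining $\Psi(f)$ to $[\lambda_1,\delta^5]$. By \eqref{eq:ell} and Proposition~\ref{prop:key},
\[
(1-2\delta)\,\phi(\rho)\ln\frac{\delta^5}{\lambda_1}-\frac Q{\lambda_1}\le\Psi(f)\le(c+6\delta)L\,\phi(\rho).
\]
Since $Q/\lambda_1=\phi(\rho)$, we get $\ln(\delta^5/\lambda_1)\le cL+C$, which is the assertion.
\end{proof}

\begin{corollary}\label{cor:kkl}
For $n\ge3$, every $f:X^n\to\{0,1\}$ with mean $\rho$ satisfies
\[
\max_iI_f(i)\ge\Big(\frac1n\sum_iI_f(i)^2\Big)^{1/2}
\ge\frac{\phi(\rho)}{c_X}\cdot\frac{\ln n-7\ln\ln n-O_X(1)}{n}.
\]
The same holds for the entropy influences, with $1$ in place of $c_X$.
\end{corollary}

\begin{proof}
Let $\tau$ be the middle expression, and put $c=c_X$. We may assume that $0<\rho<1$ and $\tau\le\phi(\rho)\ln n/(cn)$. Then
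\[
L=\frac{I_f}{\phi(\rho)}\le\frac{n\tau}{\phi(\rho)}\le\frac{\ln n}c,
\qquad
\sum_i\AI_f(i)^2\le n\tau^2\le\frac{\phi(\rho)\ln^2n}{c^2n}.
\]
Theorem~\ref{thm:kkl} now gives $e^{-cL}=O_X(\ln^7n/n)$. Taking logarithms and using $\tau\ge\phi(\rho)L/n$ proves the bound. The proof for the entropy influences is identical.
\end{proof}

\begin{remark}
The factor $\phi(\rho)/c_X$ is asymptotically best possible for every $X$ and every $\rho\in(0,1)$. In Example~\ref{ex:tribes} take $M=\lceil q^{-1}\ln(1/s)\rceil$ with $s=\max(\rho,1-\rho)$, and let $w\to\infty$. The mean of $F$ or of $1-F$ tends to $\rho$, and all the influences equal
\[
(1+o(1))\,\frac{\phi(\rho)}{p\ln(1/p)}\cdot\frac{\ln n}n .
\]
For functions with mean tending to $\frac12$, the optimal coefficient of $\frac{\ln n}n$ is therefore $1$ on $\{0,1\}^n$, and $\frac{e\ln2}2\approx0.942$ on $[0,1]^n$.

Since $\phi(\rho)\ge\Var[f]$, on the uniform cube Corollary~\ref{cor:kkl} also gives
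\[
\sum_iI_f(i)^2\ge\Big(\frac4{\ln^22}-o(1)\Big)\Var[f]^2\,\frac{\ln^2n}n .
\]
This inequality is proved in~\cite{FS} with the constant $4$, and $4/\ln^22$ is the value predicted there to be optimal.
\end{remark}

\end{document}
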